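\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bL}{\mathbf L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\STop}{\mathrm{STop}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SG}{\mathrm{SG}}
\DeclareMathOperator{\Ext}{Ext}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Topological bordism and the image of $J$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that at every odd prime the unit of the topological bordism spectrum $M\STop$ extends over the connective image of $J$ spectrum $j$, and that $M\SO\wedge j$ is a wedge summand of $M\STop$. It follows that, away from $2$, topological bordism classes are determined by the Sullivan--Ranicki fundamental class and one secondary invariant. It also follows that Steenrod's problem for topological and PL manifolds has an answer in terms of smooth bordism and one Adams operation. We deduce these results from a general theorem: the unit of a commutative ring spectrum extends over $j$ if and only if $v_2$ vanishes in its homotopy modulo $(p,v_1)$.
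\end{abstract}
\maketitle

\section{Introduction}

In \cite{LM}, Laures and McClure identified Quinn's bordism spectrum of oriented topological manifolds with $M\STop$ as a commutative ring spectrum. They also proved that the Sullivan--Ranicki orientation, which maps $M\STop$ to the symmetric L-spectrum of $\Z$, is a map of commutative ring spectra. In this paper we use commutativity to determine how much of topological bordism can be recovered from L-theory.

At the prime $2$ ordinary homology already suffices, because $M\STop_{(2)}$ is a generalized Eilenberg--Mac\,Lane spectrum \cite{BLP}. From now on let $p$ be an odd prime. Work of Sullivan, Tsuchiya and May gives a $p$-local equivalence
\begin{equation}\label{classical}
M\STop\simeq M\SO\wedge MC,
\end{equation}
where $MC$ is the Thom spectrum over the classifying space of the cokernel of $J$. The homology of $M\STop$ is known \cite{Tsu,CLM}, and so is its homotopy modulo torsion and in low degrees \cite{Pet,MM}. To our knowledge, however, no counterpart of the splitting theorems for smooth oriented and Spin bordism \cite{ABP} has been found for $MC$, and no complete set of invariants has been found for the odd torsion in topological bordism.

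Let $\bL$ be the connective cover of the $p$-local symmetric L-spectrum of $\Z$, and let $\bL\langle1\rangle$ be its $0$-connected cover. As a ring spectrum $\bL$ is equivalent to $ko_{(p)}$ (see \cite{LN,Ban}), so it has Adams operations. Fix an integer $a$ which generates $(\Z/p^2)^\times$. The connective image of $J$ spectrum $j$ fits into a fiber sequence
\begin{equation}\label{jL}
j\longrightarrow\bL\xrightarrow{\ \theta\ }\bL\langle1\rangle,
\end{equation}
in which $\theta$ lifts $\psi^a-1$. We prove the following splitting theorem.

\begin{thm}\label{split}
Let $p$ be an odd prime.

{\rm(i)} The unit $S\to M\STop_{(p)}$ extends over $j$. Hence the Hurewicz map
\[
M\STop_{(p)}\to j\wedge M\STop
\]
is the inclusion of a wedge summand.

{\rm(ii)} $M\SO\wedge j$ is a retract of $M\STop_{(p)}$, by maps which preserve the units.
\end{thm}

The first application is to the classification of manifolds up to bordism. Let $M$ be a closed oriented topological $n$-manifold with stable normal bundle $\nu$, and let $f:M\to Z$ be a map. The Sullivan--Ranicki orientation provides a fundamental class $[M]_\bL$, and we put
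\[
\lambda(M,f)=(\nu,f)_*[M]_\bL\in\bL_n(B\STop\times Z).
\]
Write $W=M\STop\wedge Z_+$. The Thom isomorphism identifies $\lambda(M,f)$ with the Hurewicz image of $[M,f]$ in $\bL_n(W)$. If it vanishes, then by \eqref{jL} the Hurewicz image in $j_n(W)$ is an element
\[
e(M,f)\in\operatorname{coker}\bigl(\theta:\bL_{n+1}(W)\to\bL\langle1\rangle_{n+1}(W)\bigr).
\]

\begin{thm}\label{invariants}
{\rm(i)} The class $[M,f]$ is zero in $\Omega^{\STop}_n(Z)_{(p)}$ if and only if $\lambda(M,f)=0$ and $e(M,f)=0$.

{\rm(ii)} An element of $j_n(W)$ comes from $\Omega^{\STop}_n(Z)_{(p)}$ if and only if its images under the two unit maps $j_n(W)\to(j\wedge j)_n(W)$ agree.

{\rm(iii)} If $\lambda(M,f)=0$ and $\lambda(M',f')=0$, then $[M\times M',f\times f']$ is $p$-locally zero.
\end{thm}

The second application is to Steenrod's problem, which asks for the homology classes of the form $f_*[M]$; see \cite{Thom} and \cite[Chapter IV]{Rud}. Such a class must lift to $\bL$-homology. The next theorem gives a condition which is both necessary and sufficient, and in which neither $B\STop$ nor the cokernel of $J$ appears.

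\begin{thm}\label{steenrod}
For a space $Z$ and a class $x\in H_n(Z;\Z)$ the following are equivalent.

{\rm(a)} $x$ is represented by a closed oriented topological manifold.

{\rm(b)} $x$ is represented by a closed oriented PL manifold.

{\rm(c)} For each odd prime $p$ there is a $u\in\bL_n(M\SO\wedge Z_+)$ with $\theta(u)=0$ whose image in $H_n(Z;\Z_{(p)})$ is $x$.
\end{thm}

Both applications are sharp. The invariant $e$ cannot be omitted, and a class which lifts to $\bL$-homology need not be representable (Proposition \ref{sharp}).

Theorem \ref{split} is a consequence of a result about arbitrary commutative ring spectra. Let $V(1)=S/(p,v_1)$ be the Smith--Toda complex. Fix an element $v_2\in\pi_{2p^2-2}V(1)$ whose projection to the top cell is $\beta_1$; such an element exists for all odd $p$ \cite{Toda}.

\begin{thm}\label{general}
For a $p$-local commutative ring spectrum $R$ the following are equivalent.

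{\rm(a)} The image of $v_2$ in $\pi_{2p^2-2}(R\wedge V(1))$ is zero.

{\rm(b)} The unit of $R$ extends over $j$.

{\rm(c)} The map $R\to j\wedge R$ has a left inverse.
\end{thm}

Thus one relation, in one degree, forces the whole cokernel of $J$ spectrum to map trivially to $R$. The closest earlier results lie lower in the chromatic filtration. They are Steinberger's criteria for an $H_\infty$ ring spectrum to be a wedge of Eilenberg--Mac\,Lane spectra \cite[Section III.4]{BMMS}, and the Hopkins--Mahowald theorem (see \cite{AB}).

\begin{remark}
The extensions in Theorems \ref{split} and \ref{general} are maps of spectra, and we do not assert that they are multiplicative. We also do not calculate the summand complementary to $M\SO\wedge j$. The commutativity of the bordism spectrum is essential to the proof, while the orientation is needed only as a map of ring spectra up to homotopy.
\end{remark}

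The paper is arranged as follows. Sections \ref{background}--\ref{pfgeneral} contain the proof of Theorem \ref{general}. There is a universal commutative ring spectrum $T$ satisfying (a), and the main task is to find a $j$-linear section of $j\wedge T\to j\wedge j$. In Section \ref{subalgebra} we find a section in homology. It is hard to realize this directly, because $j\wedge j$ has torsion of unbounded order. In Section \ref{idempotents} we use transfers to cut down the extended powers which make up $j\wedge T$, until what remains to be discarded is free over the exterior algebra on $Q_0$ and $Q_1$. Section \ref{realize} shows that such summands can be removed. In Section \ref{pfgeneral} we pass from $j$-modules back to spectra. Sections \ref{pfsplit} and \ref{pfapp} prove the geometric theorems, and Appendix \ref{transfer} supplies a calculation with the transfer.

Several of the methods have well-known ancestors. Section \ref{realize} is a variant of Margolis's theorem on free summands \cite{Mar}. The use of transfers and iterated self-maps to split extended powers is in the tradition of \cite{KP} and \cite{SW}. The last step is a spectrum-level form of the Milnor--Moore argument \cite{MiMo}.

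\subsection*{Notations}
Spectra are localized at $p$, and $q=2p-2$. ``Commutative'' means $E_\infty$. A map is \emph{unital} if it commutes up to homotopy with given maps from $S$. We write $H$ for $H\F_p$ and $A$ for the Steenrod algebra. The subalgebra of $A$ generated by $\beta$ and $P^1$ is $A(1)$, and the exterior algebra on the Milnor primitives $Q_0=\beta$ and $Q_1$ is $E(1)$. Steenrod operations act on homology by duality. Upper indices, as in $Q^s$, denote Dyer--Lashof operations. Finally, $D_kZ=(Z^{\wedge k})_{h\Sigma_k}$.

\section{Background for the proof of Theorem \ref{general}}\label{background}

We take $j$ to be the connective cover of the $K_{(p)}$-local sphere \cite{Bou}, so that it is a commutative ring spectrum. The connective Adams summand $\ell$ is the connective cover of a $K_{(p)}$-local commutative ring spectrum \cite{BR}, and is therefore a commutative $j$-algebra. Every map of $K_{(p)}$-local spectra is linear over the local sphere. Thus $\psi^a-1$ gives a fiber sequence of $j$-modules
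\begin{equation}\label{jl}
j\longrightarrow\ell\xrightarrow{\ \theta\ }\Sigma^q\ell .
\end{equation}
It differs from \eqref{jL} by summands on which $\theta$ is an equivalence.

Let $c$ be the fiber of the unit $S\to j$. The unit is onto in homotopy, and the first nonzero homotopy group of $c$ is $\pi_{pq-2}c=\pi_{pq-2}S=\Z/p$, generated by $\beta_1$.

We need the homology of $j$. Let $\bar\xi_n$ and $\bar\tau_n$ be the conjugates of Milnor's generators of the dual Steenrod algebra $A_*$.

\begin{prop}[{\cite[Section 7]{AR}}]\label{Hj}
The image of $H_*j\to A_*$ is
\[
B=\F_p[\bar\xi_1^{\,p},\bar\xi_2,\bar\xi_3,\ldots]\otimes E[\bar\tau_2,\bar\tau_3,\ldots].
\]
The kernel is a square-zero ideal, and is a free $B$-module on one generator of degree $pq-1$.
\end{prop}

This can be read off from \eqref{jl}, since $\theta$ induces a unit multiple of $\partial/\partial\bar\xi_1$ on $H_*\ell$.

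\begin{definition}
Let $g:\Sigma^{2p^2-2}DV(1)\to S$ be the Spanier--Whitehead dual of $v_2$. Let $X$ be the cofiber of $g$, and let $V=X/S=\Sigma^{2p^2-1}DV(1)$.
\end{definition}

The homology of $V$ is free over $E(1)$ on one generator $\tau_2$. It has the basis
\[
\tau_2,\qquad \xi_2=\beta\tau_2,\qquad z=P^1_*\xi_2,\qquad b=\beta z,
\]
in degrees $2p^2-1$, $2p^2-2$, $pq$ and $pq-1$.

\begin{lemma}\label{X}
{\rm(i)} The unit of a ring spectrum $R$ extends over $X$ if and only if $v_2$ maps to zero in $\pi_*(R\wedge V(1))$.

{\rm(ii)} There is a unital map $X\to j$, and it induces an isomorphism in homology in degrees $\le 2p^2-1$.
\end{lemma}

\begin{proof}
Part (i) is duality. Since $\ell\wedge V(1)\simeq H$, the homotopy of $j\wedge V(1)$ lies in degrees $0$ and $q-1$, and so (i) gives a unital map $X\to j$. The bottom cell of $V$ is attached to $S$ by $\beta_1$, up to sign. Hence the induced map $V\to j/S=\Sigma c$ is an isomorphism on the lowest homotopy group, and is nonzero on $b$. Every nonzero $E(1)$-submodule of $H_*V$ contains $b$, so $H_*V\to H_*(j/S)$ is injective. By Proposition \ref{Hj}, the target has total dimension four in degrees $\le2p^2-1$.
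\end{proof}

We fix such a map, and scale $\tau_2$ so that its image in $A_*$ is $\bar\tau_2$.

\section{Summands of $j$-modules}\label{realize}

For a $j$-module $N$, let $H^j_*N=\pi_*(H\wedge_jN)$, and let $H_j^*N$ be its dual. The algebra $A_j=H_j^*H$ of $j$-linear operations acts on both. It is a connected Hopf algebra of finite type, and there is an Adams spectral sequence for $j$-modules whose $E_2$-term is $\Ext$ over $A_j$ \cite{BL}. The algebra of $\ell$-linear operations is $E(1)$, and forgetting linearity gives maps of Hopf algebras
\[
E(1)\to A_j\to A
\]
whose composite is the inclusion. In particular $A_j$ is free over $E(1)$ \cite{MiMo}. For a spectrum $Z$ we have $H^j_*(j\wedge Z)=H_*Z$, and here $A_j$ acts through $A$.

\begin{lemma}\label{Aj}
{\rm(i)} The image of $A_j\to A$ is contained in $A(1)$.

{\rm(ii)} For each $A_j$-module $M$ there is an exact sequence
\[
0\to\Sigma^qA_j\otimes_{E(1)}M\to A_j\otimes_{E(1)}M\to M\to0.
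\]
\end{lemma}

\begin{proof}
As an $\ell$-module, $H$ is $\ell\wedge V(1)$. Hence $A_j\cong H_j^*\ell\otimes H^*V(1)$ additively, and the restriction $A_j\to H_j^*\ell$ is onto. It factors through $A_j\otimes_{E(1)}\F_p$, and a comparison of dimensions gives $H_j^*\ell=A_j\otimes_{E(1)}\F_p$.

The map $H_j^*\ell\to H_j^*j=\F_p$ is onto, so \eqref{jl} gives (ii) for $M=\F_p$. The general case follows by tensoring with $M$ and using the isomorphism $(A_j\otimes_{E(1)}\F_p)\otimes M\cong A_j\otimes_{E(1)}M$.

The case $M=\F_p$ also shows that $A_j$ is generated by $E(1)$ and one element of degree $q$. The image of that element in $A$ is a multiple of $P^1$, which proves (i).
\end{proof}

Let us call a $j$-module \emph{small} if it is bounded below and each of its homotopy groups is finite. For an endomorphism $f$ of a graded $\F_p$-vector space of finite type, the \emph{stable image} of $f$ is $\bigcap_n\operatorname{im}f^n$. This is an exact functor of the pair consisting of the vector space and $f$.

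\begin{lemma}\label{fitting}
Let $f$ be a self-map of a small $j$-module $N$. There is a wedge summand of $N$ whose homology is the stable image of $f$ on $H^j_*N$.
\end{lemma}

\begin{proof}
The ring $[N,N]_j$ is the inverse limit of the finite rings $[\tau_{\le n}N,\tau_{\le n}N]_j$. The sequence $f^{n!}$ therefore converges to an idempotent, which induces the projection onto the stable image. Its telescope is the required summand.
\end{proof}

\begin{lemma}\label{margolis}
Let $N$ be a small $j$-module, and let $\epsilon$ be an $A_j$-linear idempotent of $H^j_*N$ whose image is free over $E(1)$. Then $\epsilon$ is induced by a $j$-linear self-map of $N$.
\end{lemma}

\begin{proof}
Let $F\subset H_j^*N$ be the image of the dual idempotent. It is both free and injective over $E(1)$. By Lemma \ref{Aj}(ii) and change of rings,
\begin{equation}\label{ext}
\Ext^s_{A_j}(F,M)=0=\Ext^s_{A_j}(M,F)\qquad\text{for all $M$ and all $s\ge2$.}
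\end{equation}
The same lemma gives a free resolution of $F$ of length one. It is induced by a $j$-linear map between locally finite wedges of suspensions of $H$. The fiber $N'$ of this map is small, and $H_j^*N'=F$.

The Adams towers of small modules converge, and the obstructions to realizing an $A_j$-linear map lie in the groups $\Ext^{s,s-1}$ with $s\geq2$. By \eqref{ext}, the inclusion of $F$ and the projection onto $F$ are induced by maps $N\to N'$ and $N'\to N$. Their composite induces $\epsilon$.
\end{proof}

\section{A subalgebra of the homology of extended powers}\label{subalgebra}

Let $\cP_k=H_*D_kV$ and $\cP=\bigoplus_{k\ge0}\cP_k$. We call $k$ the \emph{weight}, and write $\cD_k\subset\cP_k$ for the decomposable elements. We recall four standard facts; see \cite[Chapter I]{CLM} and \cite[Sections III.1 and IX.2]{BMMS}.

\smallskip
(P1) $\cP$ is the free graded commutative algebra on the classes
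\[
\beta^{\varepsilon_1}Q^{s_1}\cdots\beta^{\varepsilon_n}Q^{s_n}x,\qquad x\in\{b,z,\xi_2,\tau_2\},\quad n\ge0,
\]
such that $s_i\le ps_{i+1}-\varepsilon_{i+1}$ and each $Q^{s_i}$ is applied to a class of degree less than $2s_i$. We refer to these as the \emph{generators}.

(P2) For a spectrum $Z$, the homology $H_*D_pZ$ is spanned by $p$-fold products and by the classes $\beta^\varepsilon Q^su$. The products span the $p$-th graded symmetric power of $H_*Z$. A basis for a complement consists of the $\beta^\varepsilon Q^su$ with $2s>|u|$, where $u$ runs through a basis of $H_*Z$. The operations are additive, and $Q^su$ is $u^p$ if $2s=|u|$ and is zero if $2s<|u|$. This description is natural for $H$-module maps $H\wedge Z\to H\wedge Z'$.

(P3) The diagonal $V\to V\vee V$ makes $\cP$ a Hopf algebra in which the generators are primitive. The component $\Delta_{i,k-i}:D_kV\to D_iV\wedge D_{k-i}V$ of the coproduct is the transfer.

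(P4) The Nishida relations for $P^1$ are
\[
P^1_*Q^s=(s-1)Q^{s-1},\qquad P^1_*\beta Q^s=s\,\beta Q^{s-1}-Q^{s-1}\beta .
\]
With the sign convention $Q_1=P^1_*\beta-\beta P^1_*$, they give
\begin{equation}\label{Q1}
Q_1Q^s=\beta Q^{s-1}-Q^{s-1}\beta.
\end{equation}

\begin{definition}
(i) For $n\ge2$, let $\tau_{n+1}=Q^{p^n}\tau_n$ and $\xi_{n+1}=\beta\tau_{n+1}$. Thus $\tau_n$ and $\xi_n$ are generators of weight $p^{n-2}$, in degrees $2p^n-1$ and $2p^n-2$.

(ii) Let $\cH\subset\cP$ be the subalgebra generated by $b$, $z$ and all $\tau_n$ and $\xi_n$ with $n\ge2$. Let $\cH_k=\cH\cap\cP_k$.
\end{definition}

\begin{lemma}\label{closed}
$\cH$ is a sub Hopf algebra of $\cP$, and each $\cH_k$ is an $A_j$-submodule of $\cP_k$.
\end{lemma}

\begin{proof}
The first statement follows from (P3). By (P4) we have $P^1_*\tau_{n+1}=0$ and $P^1_*\xi_{n+1}=-\xi_n^p$. Since $\beta$ and $P^1_*$ are derivations, they preserve $\cH$. Now apply Lemma \ref{Aj}(i).
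\end{proof}

\begin{definition}
Let $T$ be the free commutative ring spectrum on the unital spectrum $X$. Thus maps of commutative ring spectra $T\to R$ correspond to maps $X\to R$ under $S$.
\end{definition}

Lemma \ref{X} gives a map of commutative ring spectra $T\to j$. The composite $j\wedge X\to j\wedge j\to j$ splits the unit, so that $j\wedge X\simeq j\vee(j\wedge V)$ as unital $j$-modules. Hence $j\wedge T$ is the free commutative $j$-algebra on $j\wedge V$, and we obtain a map of commutative $j$-algebras
\begin{equation}\label{Phi}
\Phi:\bigvee_{k\ge0}j\wedge D_kV\simeq j\wedge T\longrightarrow j\wedge j .
\end{equation}
Applying $H^j_*$ gives an $A_j$-linear ring map $\Phi_*:\cP\to H_*j$, which preserves Dyer--Lashof operations.

\begin{lemma}\label{iso}
{\rm(i)} $\Phi_*$ restricts to an isomorphism $\cH\to H_*j$.

{\rm(ii)} There is an $A_j$-linear retraction $\cP_k\to\cH_k$ for each $k$.
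\end{lemma}

\begin{proof}
In $A_*$ we have Steinberger's formulas $Q^{p^n}\bar\tau_n=\bar\tau_{n+1}$ and $\beta\bar\tau_n=\pm\bar\xi_n$ \cite[Section III.2]{BMMS}. Together with Lemma \ref{X}(ii), they show that $z$, $\xi_n$ and $\tau_n$ map to unit multiples of $\bar\xi_1^{\,p}$, $\bar\xi_n$ and $\bar\tau_n$ in $B$. By the same lemma, $b$ maps to a generator of the kernel of $H_*j\to B$. Part (i) now follows from Proposition \ref{Hj}. For (ii), take the composite $\cP_k\to H_*j\cong\cH\to\cH_k$.
\end{proof}

\section{A family of idempotents}\label{idempotents}

The purpose of this section is to realize the subalgebra $\cH$.

\begin{prop}\label{key}
For each $k\geq0$ there is a $j$-linear self-map $\pi_k$ of $j\wedge D_kV$ which induces a projection of $\cP_k$ onto $\cH_k$.
\end{prop}

The essential case is that in which $k$ is a power of $p$, and for this we need two lemmas. Let
\[
k=p^r,\qquad m=p^{r-1},\qquad r\ge1.
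\]
Let $\Sigma_p\wr\Sigma_m\subset\Sigma_k$ be the stabilizer of a partition into $p$ blocks of size $m$. The inclusion and the transfer give maps
\[
\mu:D_pD_mV\to D_kV,\qquad t:D_kV\to D_pD_mV .
\]
The index of the subgroup is $\prod_{i=1}^p\binom{im-1}{m-1}$, which is $1$ modulo $p$. So $\mu t$ is the identity in homology.

\begin{lemma}\label{trans}
{\rm(i)} Let $y=y_1\cdots y_n\in\cP_k$ be a product of $n\ge2$ generators. Then $t(y)$ is a linear combination of $p$-fold products $u_1\cdots u_p\in H_*D_p(D_mV)$, where each $u_i\in\cP_m$ is a product of some of $y_1,\ldots,y_n$.

{\rm(ii)} In $H_*D_p(D_mV)$ we have
\[
t(\tau_{r+2})=Q^{p^{r+1}}\tau_{r+1},\qquad t(\xi_{r+2})=\beta Q^{p^{r+1}}\tau_{r+1}.
\]
\end{lemma}

The proof is given in Appendix \ref{transfer}.

\begin{definition}
(i) Let $\cG\subset H_*D_p(D_mV)$ be spanned by the $p$-fold products of elements of $\cH_m$ and by the classes $\beta^\varepsilon Q^su$ with $u\in\cH_m$.

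(ii) Let $\cG_0\subset\cG$ be spanned by the same products, the classes $\beta^\varepsilon Q^su$ with $u\in\cH_m\cap\cD_m$, and the two classes $\beta^\varepsilon Q^{p^{r+1}}\tau_{r+1}$.
\end{definition}

\begin{lemma}\label{free}
$\cG$ and $\cG_0$ are $E(1)$-submodules, and $\cG/\cG_0$ is free over $E(1)$.
\end{lemma}

\begin{proof}
The first statement follows from (P4), since $\cH_m$ and $\cD_m$ are closed under $\beta$ and $P^1_*$.

A basis for $\cH_m$ modulo decomposables is made up of pairs $(x,\beta x)$. These are $(\tau_{r+1},\xi_{r+1})$ and, when $r=1$, also $(z,b)$. For each pair put $n=\lceil|x|/2\rceil$. By (P2), a basis for $\cG/\cG_0$ consists of the classes
\[
\beta^\varepsilon Q^sx\quad(s>n),\qquad\qquad\beta^\varepsilon Q^s\beta x\quad(s\ge n).
\]
The classes $\beta^\varepsilon Q^nx$ are zero in the quotient. For $x=\tau_{r+1}$ this holds by definition, and for $x=z$ it holds because $Q^nz=z^p$. For $s>n$, equation \eqref{Q1} shows that $1$, $\beta$, $Q_1$ and $\beta Q_1$ take $Q^sx$ to
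\[
Q^sx,\qquad\beta Q^sx,\qquad\beta Q^{s-1}x-Q^{s-1}\beta x,\qquad-\beta Q^{s-1}\beta x .
\]
As $x$ and $s>n$ vary, these classes again form a basis. So the $Q^sx$ with $s>n$ generate $\cG/\cG_0$ freely.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We use induction on $k$, taking $\pi_0$ and $\pi_1$ to be identity maps. For $k\geq 1$ the module $j\wedge D_kV$ is small, because $D_kV$ is of finite type and rationally trivial.

Suppose first that $k$ is not a power of $p$. Choose $0<i<k$ with $\binom ki$ prime to $p$. Let $\pi_k$ be $\binom ki^{-1}$ times the composite of $\Delta_{i,k-i}$, the map $\pi_i\wedge_j\pi_{k-i}$, and the product. In homology its image lies in $\cH_k$, since $\cH$ is a subalgebra. It is the identity on $\cH_k$, since $\cH$ is a subcoalgebra and the transfer followed by the product is multiplication by $\binom ki$.

Now let $k=p^r$ and $m=k/p$. The extended power of $\pi_m$ in the category of $j$-modules is a self-map $D_p\pi_m$ of $j\wedge D_pD_mV$. By (P2) it induces a projection onto $\cG$. Consider the self-map
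\[
f=\mu\circ D_p\pi_m\circ t
\]
of $j\wedge D_kV$. Its effect in homology has the following properties.

\smallskip
(1) $f$ is the identity on $\cH_k$. Indeed, $\cH_k$ is spanned by $\tau_{r+2}$, $\xi_{r+2}$ and products of two or more generators of $\cH$. Lemma \ref{trans} gives $t(\cH_k)\subset\cG_0$, so $f=\mu t$ on $\cH_k$.

(2) $f(\cD_k)\subset\cH_k$. By Lemma \ref{trans}(i), $D_p\pi_m\circ t$ takes $\cD_k$ into the span of the $p$-fold products of elements of $\cH_m$.

(3) The endomorphism of $\cP_k/(\cH_k+\cD_k)$ induced by $f$ factors $E(1)$-linearly through $\cG/\cG_0$. We have just seen that $D_p\pi_m\circ t$ takes $\cH_k+\cD_k$ into $\cG_0$. In the other direction, $\mu(\cG_0)\subset\cH_k+\cD_k$ by the Cartan formula.

\smallskip
Let $I\subset\cP_k$ be the stable image of $f$. By (1) and (2), the stable image of $f$ on $\cH_k+\cD_k$ is $\cH_k$. By exactness, $I/\cH_k$ is the stable image of $f$ on $\cP_k/(\cH_k+\cD_k)$. By (3) this is a retract of $\cG/\cG_0$, so by Lemma \ref{free} it is free over $E(1)$.

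Lemma \ref{fitting} gives a $j$-linear self-map $e$ which induces a projection of $\cP_k$ onto $I$. Lemma \ref{iso}(ii) gives an $A_j$-linear decomposition $I=\cH_k\oplus F$, with $F\cong I/\cH_k$. Thus
\[
\cP_k=\cH_k\oplus F\oplus\ker e_*
\]
as $A_j$-modules. By Lemma \ref{margolis}, the projection onto $F$ is induced by a $j$-linear map $e'$. We take $\pi_k=e-e'$.
\end{proof}

\begin{cor}\label{section}
The map $\Phi:j\wedge T\to j\wedge j$ has a $j$-linear section.
\end{cor}

\begin{proof}
Let $N_0=j$. For $k\geq1$, Proposition \ref{key} and Lemma \ref{fitting} give a summand $N_k$ of $j\wedge D_kV$ with homology $\cH_k$. By Lemma \ref{iso}(i), the composite
\[
\bigvee_kN_k\to j\wedge T\to j\wedge j
\]
is an isomorphism on $H^j_*$. Its source and target are connective, with finitely generated homotopy groups over $\Z_{(p)}$, so it is an equivalence.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{pfgeneral}

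We begin with the universal case.

\begin{prop}\label{universal}
The unit $\eta:S\to T$ extends over $j$.
\end{prop}

\begin{proof}
Let $\iota:c\to S$ be the fiber of $S\to j$, and put $\varphi=\eta\iota$. We must show that $\varphi$ is null.

Let $i:K\to T$ be the fiber of $T\to j$. By \eqref{Phi}, $T/S$ is $(pq-2)$-connected and has finite homotopy groups. The same is true of $j/S$. Hence $K$ is $0$-connected, and $\pi_nT$ is finite for $n>0$. The map $\eta$ induces a map of fibers $\kappa:c\to K$ with $i\kappa=\varphi$.

The $j$-module map $j\wedge\iota$ is null, since $j\to j\wedge j$ is split by the multiplication. The map $j\wedge i$ is a split monomorphism of $j$-modules, by Corollary \ref{section}. It follows that $j\wedge\kappa$ is null, and hence so is the composite $c\to K\to j\wedge K$. Therefore $\kappa=(\iota\wedge K)\circ\kappa'$ for some $\kappa':c\to c\wedge K$. This exhibits $\varphi$ as the composite
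\begin{equation}\label{recursion}
c\xrightarrow{\ \kappa'\ }c\wedge K\xrightarrow{\ \varphi\wedge i\ }T\wedge T\longrightarrow T .
\end{equation}

Give $c$ a cell structure of finite type, with cells in positive dimensions. Since $K$ is $0$-connected, the restriction of $\kappa'$ to the skeleton $c^{(n+1)}$ factors through $c^{(n)}\wedge K$. So \eqref{recursion} shows that if $\varphi$ is null on $c^{(n)}$ then it is null on $c^{(n+1)}$. By induction it is null on every skeleton. The groups $[\Sigma c^{(n)},T]$ are finite, so their $\lim^1$ vanishes and $\varphi$ is null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
If (a) holds, Lemma \ref{X}(i) gives a unital map $X\to R$ and hence a ring map $T\to R$. Proposition \ref{universal} then gives (b). Conversely, (b) implies (a) by Lemma \ref{X}.

A unital map $j\to R$ gives the left inverse $j\wedge R\to R\wedge R\to R$ required in (c). A left inverse as in (c) gives a unital map $j\to j\wedge R\to R$.
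\end{proof}

\section{Proof of Theorem \ref{split}}\label{pfsplit}

The point is that $X$ is a Thom spectrum. The source $\Sigma^{-1}V$ of $g$ has cells in dimensions from $pq-2$ to $pq+q$, and $pq+q<2(pq-2)$ for all odd $p$. By the suspension theorem, $\Sigma^{-1}V$ is the suspension spectrum of a simply connected finite complex $Y$ whose reduced integral homology is $p$-torsion. Adding $1$ to the adjoint of $g$ gives a based map
\[
\gamma:Y\to\SG .
\]
The spherical fibration over $\Sigma Y$ with clutching function $\gamma$ has as its Thom spectrum the cofiber $X$ of $g$.

\begin{proof}[Proof of Theorem \ref{split}(i)]
By Sullivan's theorem, $G/\Top$ is $p$-locally equivalent to $B\SO$ (see \cite{Sul} and \cite[Chapter 4]{MM}). Therefore
\[
[Y,G/\Top]\cong\widetilde{KO}{}^0(Y)_{(p)}.
\]
This group is zero, because $v_1$ induces an isomorphism in K-theory and so $V(1)$ is K-acyclic. Thus $\gamma$ lifts to $\STop$, and the fibration over $\Sigma Y$ comes from a stable topological bundle. Passing to Thom spectra gives a unital map $X\to M\STop$. Since $M\STop$ is commutative, the result follows from Lemma \ref{X}(i) and Theorem \ref{general}.
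\end{proof}

For part (ii) we state \eqref{classical} precisely. Let $BC$ be the fiber of the infinite loop map $B\SG_{(p)}=BSL_1S\to BSL_1j$. This is the classifying space for $j$-oriented spherical fibrations. Its Thom spectrum $MC$ is a commutative ring spectrum, with a tautological orientation $MC\to j$. The classical theorem says that there is a unital $p$-local equivalence $M\STop\simeq M\SO\wedge MC$; see \cite[Chapter 5]{MM}, and \cite[Sections V.4, V.6 and VIII.3]{May} for this description of $BC$. We do not need the factor $M\SO$ to be included by the forgetful map.

\begin{proof}[Proof of Theorem \ref{split}(ii)]
The composite of $g$ with $S\to j$ is null, so $\gamma$ becomes null in $SL_1j$. Hence $\Sigma Y\to B\SG_{(p)}$ lifts to $BC$, and there is a unital map $X\to MC$. Theorem \ref{general} gives a unital map $j\to MC$. The composite $j\to MC\to j$ is unital, and $\pi_*S\to\pi_*j$ is onto, so this composite is the identity on homotopy groups. Thus $j$ is a retract of $MC$. Now smash with $M\SO$.
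\end{proof}

\begin{remark}
The groups $\bL_*M\SO$ and $\bL\langle1\rangle_*M\SO$ lie in degrees divisible by $4$. So part (ii) shows that the finite group
\[
\operatorname{coker}\bigl(\theta:\bL_{4i}M\SO\to\bL\langle1\rangle_{4i}M\SO\bigr)
\]
is a direct summand of $\Omega^\STop_{4i-1}$ for every $i$.
\end{remark}

\section{Proofs of Theorems \ref{invariants} and \ref{steenrod}}\label{pfapp}

By topological transversality \cite{FQ}, the group $\Omega_n^\STop(Z)_{(p)}$ is $\pi_nW$, where $W=M\STop\wedge Z_+$.

\begin{proof}[Proof of Theorem \ref{invariants}]
By Theorem \ref{split}(i), $W\to j\wedge W$ is a split monomorphism. Part (i) follows from this and the exact sequence of \eqref{jL}.

For part (ii), consider the diagram
\[
\pi_nU\to j_n(U)\rightrightarrows(j\wedge j)_n(U),
\]
which is natural in the spectrum $U$. It is a split equalizer when $U=j\wedge W$. It is therefore an equalizer for the retract $U=W$.

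For part (iii), let $\overline\bL$ be the fiber of $S\to\bL$. A bordism class with $\lambda=0$ lifts to $\overline\bL\wedge W$, so a product of two such classes lifts to $\overline\bL\wedge\overline\bL\wedge M\STop\wedge(Z\times Z')_+$. By Theorem \ref{split}(i), it suffices to show that $\overline\bL\wedge\overline\bL\to S\to j$ is null. By \eqref{jL}, the map $\overline\bL\to j$ lifts to $N=\Sigma^{-1}\bL\langle1\rangle$. So the map in question factors through $\overline\bL\wedge N\to N$, which is null because $N$ is an $\bL$-module.
\end{proof}

\begin{proof}[Proof of Theorem \ref{steenrod}]
Membership in the image of a homomorphism can be checked one prime at a time. At $2$ every class is in the image of smooth bordism, since $M\SO_{(2)}$ is a generalized Eilenberg--Mac\,Lane spectrum. At odd primes PL and topological bordism agree. So (a) and (b) are equivalent.

Let $p$ be odd. Theorem \ref{split}(ii) gives unital maps in both directions between $M\STop$ and $M\SO\wedge j$. Being unital, they commute with the truncation maps to $H\Z_{(p)}$. Hence the two homology theories have the same image in $H_n(Z;\Z_{(p)})$. By \eqref{jL}, the image of $j_n(M\SO\wedge Z_+)$ in $\bL_n(M\SO\wedge Z_+)$ is the kernel of $\theta$. So (a) and (c) are equivalent.
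\end{proof}

Finally, we show that $j$ cannot be replaced by $\bL$.

\begin{prop}\label{sharp}
Let $p$ be any odd prime.

{\rm(i)} There is no unital map $\bL\to M\STop$. In particular, the Sullivan--Ranicki orientation $M\STop\to\bL$ has no section.

{\rm(ii)} Some homology class of a finite complex lifts to $\bL$-homology but not to $p$-local topological bordism.

{\rm(iii)} Some nonzero $p$-local bordism class of a finite complex has $\lambda=0$.
\end{prop}

\begin{proof}
Let $U$ be the $(2p^2-1)$-skeleton of a minimal cell structure on $\ell$. We claim that there is no unital map $U\to M\STop$. If there were, Theorem \ref{split}(ii) would give a unital map $U\to M\SO\wedge j$. Let $y$ be the image of $\bar\tau_2\in H_*U$. The corresponding relations in $H_*\ell$ give $Q_2y=\pm1$ and $\beta Q_1y=0$.

Use Lemma \ref{X}(ii) to regard $\tau_2$ and $b$ as elements of $H_*j$. Since $H_*M\SO$ is even, we can write $y=\alpha(1\otimes\tau_2)+w\otimes b$ with $\alpha\in\F_p$ and $w\in H_*M\SO$. The Milnor primitives act trivially on $H_*M\SO$. So the first relation gives $\alpha\neq0$, while the second gives $\alpha(1\otimes b)=0$. This proves the claim.

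There are unital maps $U\to\ell\to\bL$, so (i) follows. For (ii), choose a finite complex whose suspension spectrum is $p$-locally a shift of the dual of $U$, and take the class corresponding to $U\to H\Z_{(p)}$. For (iii), let $U'$ be the fiber of $S\to U$. The composite $U'\to S\to M\STop$ is essential by the claim, and it becomes null in $\bL\wedge M\STop$. Dualizing $U'$ gives the required class.
\end{proof}

\appendix

\section{A property of the transfer}\label{transfer}

In this appendix we prove Lemma \ref{trans}. If $r=1$ then $t$ is the identity and there is nothing to prove, so we assume $r\ge2$.

Every $H$-module is determined by its homotopy groups. Consequently, for a spectrum $Z$ and a subgroup $G\subset\Sigma_k$, there is an isomorphism
\[
H_*\bigl((Z^{\wedge k})_{hG}\bigr)\cong H_*\bigl(G;(H_*Z)^{\otimes k}\bigr),
\]
compatible with inclusions and transfers. By (P3), the transfer of a generator to any proper Young subgroup is zero.

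\begin{proof}[Proof of Lemma \ref{trans}(i)]
Let $k_i$ be the weight of $y_i$. Then $y$ is the image of the class $\tilde y=y_1\times\cdots\times y_n$ in the homology of $G=\Sigma_{k_1}\times\cdots\times\Sigma_{k_n}$. The double coset formula expresses $t(y)$ as a sum over the $G$-orbits of partitions $\Pi$ of $\{1,\ldots,k\}$ into $p$ blocks of size $m$. The term for $\Pi$ is obtained by transferring $\tilde y$ to the stabilizer $G_\Pi$, and then mapping to $\Sigma_p\wr\Sigma_m$. There are two cases, depending on the action of $G_\Pi$ on the set of blocks.

\medskip\noindent
{\bf Case 1.} Suppose that the image of $G_\Pi$ in $\Sigma_p$ has order prime to $p$, and let $G'$ be the kernel. The transfer of $\tilde y$ to $G_\Pi$ is a unit multiple of the image of its transfer to $G'$. But $G'$ is a product of Young subgroups of the $\Sigma_{k_i}$, so this vanishes unless $G'=G$. If $G'=G$, then each orbit of $G$ lies in a single block, and the term is $\pm u_1\cdots u_p$ with the $u_i$ as in the statement.

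\medskip\noindent
{\bf Case 2.} Otherwise $G_\Pi$ is transitive on the blocks, so each block meets the $i$-th orbit of $G$ in $k_i/p$ points. We show that the term is zero. Let
\[
G_2=\prod_{i=1}^nC_p\wr\Sigma_{k_i/p}\subset G,
\]
and let $G_1\subset G_2$ be the preimage of the diagonal $C_p\subset C_p^n$. Then $G_1$ has index prime to $p$ in $G_\Pi$, so it suffices to show that the transfer of $\tilde y$ to $G_1$ is zero.

The transfer of $\tilde y$ to $G_2$ is a cross product of classes
\[
y_i'\in H_*\bigl(C_p;(\cP_{k_i/p})^{\otimes p}\bigr).
\]
Each coefficient module is the sum of a trivial module and a free module. The transfer to the trivial group is injective on the homology of the free summand, and $y_i'$ has zero transfer because $y_i$ is primitive. Hence $y_i'$ comes from the trivial summand. Finally, the transfer from $C_p^n$ to the diagonal vanishes with trivial $\F_p$ coefficients. Indeed, the inclusion of the diagonal is split, and since $n\geq2$ its index is divisible by $p$.
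\end{proof}

For part (ii), let $\cP'\subset\cP$ be the subalgebra on those generators in (P1) which have $x=\tau_2$.

\begin{lemma}\label{low}
A primitive element of $\cP'$ of weight $w$ and degree less than $2p^2w$ is a linear combination of the classes $\tau_n$ and $\xi_n^{p^i}$.
\end{lemma}

\begin{proof}
The primitives are spanned by the generators and their iterated $p$-th powers. Taking a power does not change the ratio of degree to weight, so it suffices to consider generators. A nonzero class $\beta^\varepsilon Q^su$ has degree at least $p|u|$. Hence, if a generator satisfies the inequality, so does each generator obtained from it by omitting outer operations.

Now use induction on the number of operations. If $s>p^n$, then $\beta^\varepsilon Q^s\tau_n$ has degree at least $2p^{n+1}+q-2$ and violates the inequality. If $s=p^n$, it is $\tau_{n+1}$ or $\xi_{n+1}$. A generator of the form $\beta^\varepsilon Q^s\xi_{n+1}=\beta^\varepsilon Q^s\beta Q^{p^n}\tau_n$ would need both $s\le p^{n+1}-1$ and $2s>2p^{n+1}-2$, so there is none.
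\end{proof}

\begin{proof}[Proof of Lemma \ref{trans}(ii)]
Since $\tau_{r+2}$ is primitive, $t(\tau_{r+2})$ has zero transfer to $(D_mV)^{\wedge p}$. The kernel of this transfer is spanned by the classes $\beta^\varepsilon Q^su$, including the $p$-th powers. By (P2), there is thus a unique expression
\[
t(\tau_{r+2})=\sum\beta^\varepsilon Q^su_{\varepsilon,s},\qquad u_{\varepsilon,s}\in\cP_m,\quad 2s-\varepsilon\ge|u_{\varepsilon,s}| .
\]
Naturality with respect to the $H$-module map $\tau_2:\Sigma^{2p^2-1}H\to H\wedge V$ shows that $u_{\varepsilon,s}\in\cP'$.

Next we use naturality with respect to the diagonal $V\to V\vee V$. This map takes $\tau_{r+2}$ to the sum of its copies in the two summands. So for $0<i<m$ the image of $t(\tau_{r+2})$ under
\[
D_pD_mV\to D_pD_m(V\vee V)\to D_p(D_iV\wedge D_{m-i}V)
\]
is zero. This image is $\sum\beta^\varepsilon Q^s\Delta_{i,m-i}u_{\varepsilon,s}$, and it follows from (P2) that each $u_{\varepsilon,s}$ is primitive.

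We also have $p|u_{\varepsilon,s}|\le|\tau_{r+2}|<2p^{r+2}$, so Lemma \ref{low} applies. Thus $u_{\varepsilon,s}$ is a multiple of $\tau_{r+1}$ or of a power of some $\xi_n$. An operation on a power of $\xi_n$ has degree congruent to $0$ or $-1$ modulo $q$. The degree of $\tau_{r+2}$ is congruent to $1$, and $q\ge4$, so such terms do not occur. For degree reasons, $t(\tau_{r+2})$ is therefore a multiple of $Q^{p^{r+1}}\tau_{r+1}$. The coefficient is $1$ because $\mu t$ is the identity. Applying $\beta$ gives the formula for $t(\xi_{r+2})$.
\end{proof}

\end{document}
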